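\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

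\title{Non-closed differential forms on liftable varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth proper variety in characteristic $p$ which lifts to the Witt vectors. By a theorem of Deligne and Illusie, its global differential forms of degree less than $p$ are closed. We show that this bound is optimal for every $p$: whenever $p\le i<n$, there is a smooth projective $\Z_p$-scheme of relative dimension $n$ whose special fibre has a global $i$-form that is not closed. In higher degrees the form can be chosen to lift modulo any given power of $p$. It follows that no fixed power of $p$ kills the differentials of the integral Hodge--de Rham spectral sequence over an unramified base. The examples come from fibre powers of the universal abelian scheme over a compact Shimura surface, and the forms are built from a partial Hasse invariant.
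\end{abstract}

\tableofcontents

\section{Introduction}

Every holomorphic form on a complex projective manifold is closed. In characteristic $p$ this fails already for $1$-forms on surfaces, as Mumford showed in \cite{Mum}. The standard remedy is to ask for an unramified lift. If a smooth proper variety over a perfect field $k$ lifts to $W_2(k)$, then its Hodge--de Rham spectral sequence satisfies $E_1^{i,j}=E_\infty^{i,j}$ for $i+j<p$, by Deligne and Illusie \cite[Corollaire 2.4]{DI}. In particular its global forms of degree less than $p$ are closed. Their theorem leaves the following question open.
\begin{quote}
\emph{If a smooth proper variety lifts to $W(k)$, are all of its global differential forms closed?}
\end{quote}
The answer is no, and we determine exactly in which degrees and dimensions it is no.

\begin{Thm}[Corollary \ref{C:sharp}]\label{T:intro1}
Let $p$ be a prime and let $0\le i<n$. The following are equivalent.
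\begin{enumerate}
\item There is a smooth projective $\Z_p$-scheme of relative dimension $n$ whose special fibre carries a global $i$-form that is not closed.
\item $i\ge p$.
\end{enumerate}
When they hold, the fibres can be taken geometrically connected, and the rank of $d$ on global $i$-forms can be made arbitrarily large.
\end{Thm}

The smallest case is a non-closed $p$-form on a variety of dimension $p+1$. All the examples start from the same object. Take a real quadratic field in which $p$ is inert, and a totally indefinite quaternion division algebra over it which is split at $p$. The associated Shimura surface has a smooth projective model $S$ over an unramified extension of $\Z_p$, carrying an abelian scheme $A$ of relative dimension $4$. Write $A^r$ for the $r$-fold fibre product of $A$ over $S$. If one does not insist on the best degree, these Kuga varieties are already counterexamples.

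\begin{Thm}[Theorem \ref{T:kuga}]\label{T:intro2}
There is a constant $c>0$ such that, for all large $r$, the map $d$ has rank at least $cr^2$ on the global $(r+1)$-forms of the special fibre of $A^r$.
\end{Thm}

A form which lifts to characteristic zero is closed. It is natural to hope that lifting it to a sufficiently high order, depending only on $p$, has the same effect. This is also false.

\begin{Thm}[Theorem \ref{T:main}]\label{T:intro3}
Let $m\ge1$ and $p^m+p^{m-1}-1\le i<n$. There are a smooth projective $\Z_p$-scheme $X$ of relative dimension $n$ and a global $i$-form $\eta$ on $X\otimes\Z/p^m$ such that $d\eta\not\equiv0\pmod p$.
\end{Thm}

We draw two main consequences. First, over an unramified base the differential $d_1$ of the integral Hodge--de Rham spectral sequence can have arbitrarily large order (Corollary \ref{C:integral}). Second, there is a liftable variety of dimension $p+1$ such that the spectral sequence fails to degenerate for \emph{every} smooth proper variety dominating it separably (Corollary \ref{C:birational}).

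We do not know whether the degree in Theorem \ref{T:intro3} is optimal when $m\ge2$, and we do not produce simply connected examples.

\vspace{.4cm}
\noindent\textbf{Strategy of proof and outline.}
Over $\mathbb C$, the surface $S$ is a quotient of a product of two upper half-planes, with coordinates $\tau_1,\tau_2$. Let $z^{(a)}$ be a linear coordinate on the $a$-th factor of $A^r$ belonging to the first real place. The expression
\[
g(\tau_1,\tau_2)\,d\tau_1\wedge dz^{(1)}\wedge\dots\wedge dz^{(r)}
\]
defines a global form on $A^r$ when $g$ is a modular form of weight $(r+2,0)$, and it is closed when $g$ does not depend on $\tau_2$. In characteristic zero there is no nonzero $g$ of this weight. At an inert prime there is a partial Hasse invariant $h$ of weight $(p,-1)$, so that $hf$ has weight $(p+1,0)$ whenever $f$ has weight $(1,1)$. The weight $(1,1)$ is ample. It therefore acquires many sections on a tamely ramified cover of $S$, and this cover can be built over the Witt vectors.

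Section \ref{S:surface} collects what we need about $S$ and $h$. In Section \ref{SS:forms} we construct the forms above algebraically and give a criterion for them not to be closed. It yields Theorem \ref{T:intro2} directly. The cover is constructed in Section \ref{SS:cover}, and in Section \ref{SS:proof} we lower the dimension and descend to $\Z_p$. The consequences are proved in Section \ref{SS:consequences}.

\vspace{.4cm}
\noindent\textbf{Relation to existing results.}
The closest earlier work is that of Petrov \cite{Pet}. Answering a question of Deligne and Illusie, he constructed a variety of dimension $p+1$ which lifts to $W(k)$ and whose Hodge--de Rham spectral sequence does not degenerate. He does so by finding a nonzero differential $H^0(\Omega^p)\to H^{p+1}(\cO)$ in the \emph{conjugate} spectral sequence. Non-degeneration then follows by counting dimensions, an argument which does not say which Hodge--de Rham differential is nonzero. Theorem \ref{T:intro1} shows that the failure can occur for $d$ on global forms, where it is birationally invariant. It also gives a different proof of the existence of liftable varieties with non-degenerate spectral sequence. For varieties which lift only over a ramified base, non-degeneration was known earlier \cite{Lang}. We know of no earlier example of a non-closed global form on a variety that lifts to $W(k)$.

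The ingredients of our construction are classical. Partial Hasse invariants are due to Goren and Goren--Oort \cite{Gor,GO}. It is known that the two tautological foliations of a surface of Hilbert modular type have unexpected positivity properties at inert primes; see Ekedahl, Shepherd-Barron and Taylor \cite{EST} and Langer \cite{Langer}. The covering trick is in the style of Bloch and Gieseker \cite{BG}. The new point is to transport this positivity to forms on the Kuga varieties.

\vspace{.4cm}
\noindent\textbf{Notation.}
The prime $p$ is arbitrary; $p=2$ is allowed. Until Section \ref{SS:consequences}, $k$ is a finite field of characteristic $p$, which we enlarge when necessary, and $W=W(k)$. For a $W$-scheme $Y$ we put $Y_m=Y\otimes_WW/p^m$, so $Y_1$ is the special fibre. Differential forms on $Y$ and $Y_m$ are relative to $W$ and $W/p^m$. A bar over a form or a section denotes reduction modulo $p$. We often write tensor products of line bundles as products, and $\Fr$ is the absolute Frobenius.

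\section{Preliminaries on a compact Shimura surface}\label{S:surface}

Nothing in this section is new. In Section \ref{SS:moduli} we fix the surface and describe its cotangent bundle. In Section \ref{SS:hasse} we recall the partial Hasse invariant, which is where the inertness of $p$ is used.

\subsection{The surface and its Hodge bundles}\label{SS:moduli}

Let $F$ be a real quadratic field in which $p$ is inert. Let $B$ be a quaternion algebra over $F$ ramified at exactly two places, both finite and prime to $p$, and let $b\mapsto b^\iota$ be its main involution. Choose a maximal $\cO_{F,(p)}$-order $\cO_B$ and an isomorphism $\cO_B\otimes\Z_p\simeq M_2(\cO_F\otimes\Z_p)$. By weak approximation there is $t\in\cO_B^\times$ with $\trd(t)=0$ and $\nrd(t)$ totally positive. Put
\[
b^*=t^{-1}b^\iota t,\qquad \langle x,y\rangle=\Tr_{F/\Q}\trd(x^\iota ty)\qquad(b,x,y\in B).
\]
Then $*$ is a positive involution preserving $\cO_B$. The form $\langle\,,\rangle$ is alternating, satisfies $\langle bx,y\rangle=\langle x,b^*y\rangle$, and is perfect on $\cO_B\otimes\Z_p$. It polarizes the complex structure on $B\otimes\R$ given by right multiplication by $-t/\sqrt{\nrd(t)}$.

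This is a PEL datum of type C, unramified at $p$. We use the following result \cite[\S5 and \S8]{Kot}. For a sufficiently small level away from $p$, the associated moduli problem is represented by a smooth quasi-projective $\Z_{(p)}$-scheme. It classifies abelian fourfolds up to prime-to-$p$ isogeny, with an action of $\cO_B$, a prime-to-$p$ polarization and a level structure. It is projective because $B$ is a division algebra. Its complex points form a finite union of quotients of the product of two upper half-planes.

Take $k\supseteq\F_{p^2}$ large enough, and let $S$ be a connected component of the base change to $W$, with geometrically connected fibres. Thus $S$ is smooth and projective of relative dimension $2$. We may suppose that the level stabilizes a self-dual lattice, so that the universal object is represented by a principally polarized abelian scheme
\[
\pi:A\to S .
\]
The bundle $H=H^1_{\mathrm{dR}}(A/S)$ carries the Gauss--Manin connection $\nabla$ and the Hodge subbundle $\omega=\pi_*\Omega^1_{A/S}$, with $H/\omega=R^1\pi_*\cO_A$. Both are respected by the action of $\cO_B\otimes W\simeq M_2(W)\times M_2(W)$.

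Let $\sigma_1,\sigma_2:\cO_F\to W$ be the two embeddings. For $i=1,2$, let $H_i$ be the summand of $H$ on which $\cO_F$ acts through $\sigma_i$ and the idempotent $\mathrm{diag}(1,0)\in\cO_B\otimes\Z_p$ acts as the identity. Then
\begin{equation}\label{E:morita}
H\simeq H_1^{\oplus2}\oplus H_2^{\oplus2},
\end{equation}
compatibly with $\nabla$ and with the Hodge filtration. The ranks can be read off over $\mathbb C$: each $H_i$ has rank $2$, and
\[
\omega_i=H_i\cap\omega,\qquad\lambda_i=H_i/\omega_i
\]
are line bundles. We set $\delta=\det H_1=\omega_1\lambda_1$. The connection induces $\cO_S$-linear maps $\omega_i\to\Omega^1_S\otimes\lambda_i$, or equivalently
\[
\kappa_i:\omega_i\lambda_i^{-1}\to\Omega^1_S .
\]

\begin{Prop}\label{P:surface}
The following hold.
\begin{enumerate}
\item The map $\kappa_1+\kappa_2:\omega_1\lambda_1^{-1}\oplus\omega_2\lambda_2^{-1}\to\Omega^1_S$ is an isomorphism.
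\item The line bundle $\delta$ is torsion.
\item The line bundle $\cM=\omega_1\omega_2$ is ample.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Suppose that a tangent vector at a geometric point of $S$ is killed by the images of $\kappa_1$ and $\kappa_2$. By \eqref{E:morita} it has zero Kodaira--Spencer class, so the corresponding first-order deformation of the abelian variety is trivial. Endomorphisms, polarizations and level structures deform in at most one way, hence the tangent vector is zero. Thus $\kappa_1+\kappa_2$ is surjective. Both sides are locally free of rank $2$.

(2) The polarization gives a perfect pairing on $H$ for which $\cO_F$ is self-adjoint. The $\sigma_1$-part $H_1^{\oplus2}$ is therefore self-dual, and $\delta^4$ is trivial.

(3) By the proof of (1), the map from $S$ to the moduli stack of principally polarized abelian fourfolds is unramified. Since $S$ is proper, the map to the coarse space is finite. A power of the determinant of the Hodge bundle descends to an ample line bundle on that space \cite[V.2.3]{FC}. So $\det\omega\simeq\cM^2$ is ample.
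\end{proof}

We write $\cN\subset\Omega^1_S$ for the image of $\kappa_1$. It is a line subbundle, and $\cN\simeq\omega_1^2\delta^{-1}$.

\subsection{The partial Hasse invariant}\label{SS:hasse}

In this subsection $H,H_i,\omega,\omega_i$ denote the restrictions to $S_1$ whenever Frobenius is involved. The Verschiebung of $A_1$ induces a horizontal, $\cO_B$-linear map
\[
V:H\to\Fr^*H
\]
whose image is $\Fr^*\omega$; see \cite[\S5]{Oda}. Since $p$ is inert, $\sigma_2(a)\equiv\sigma_1(a)^p\pmod p$ for $a\in\cO_F$. Thus $\cO_F$ acts on $\Fr^*H_1$ through $\sigma_2$, and
\begin{equation}\label{E:V}
V(H_2)=\Fr^*\omega_1=\omega_1^p .
\end{equation}

\begin{Def}
Let $\cH=\omega_1^p\omega_2^{-1}$, a line bundle on $S$. The \emph{partial Hasse invariant} $h\in H^0(S_1,\cH)$ is the restriction of $V$ to $\omega_2$.
\end{Def}

\begin{Lem}\label{L:hasse}
The section $h$ is nonzero. For every $m\ge1$, its power $h^{p^{m-1}}$ lifts to a section $h_m\in H^0(S_m,\cH^{p^{m-1}})$.
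\end{Lem}

\begin{proof}
The kernel of $V$ is stable under $\nabla$. By Proposition \ref{P:surface}(1), a local generator of $\omega_2$ and its covariant derivatives generate $H_2$. If $h$ were zero, $V$ would therefore vanish on $H_2$, contradicting \eqref{E:V}.

Lift $h$ to $S_m$ on the members of an affine open cover. Two such lifts are congruent modulo $p$, so their $p^{m-1}$-th powers agree modulo $p^m$. These powers glue.
\end{proof}

The identity which drives the rest of the paper is
\begin{equation}\label{E:key}
\omega_1^{p+1}=\cH\otimes\cM .
\end{equation}
The first factor is effective on the special fibre, and the second is ample over $W$.

\section{Forms on Kuga varieties and main results}\label{S:main}

We now turn sections of powers of $\omega_1$ into differential forms. We never need a formula for their exterior derivative. It suffices to observe that if $\eta$ and $u\eta$ are both closed, for a rational function $u$, then $du\wedge\eta=0$.

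\subsection{A line bundle of differential forms}\label{SS:forms}

Consider the exact sequence
\begin{equation}\label{E:cot}
0\to\pi^*(\Omega^1_S/\cN)\to\Omega^1_A/\pi^*\cN\to\Omega^1_{A/S}\to0 .
\end{equation}
Pullback along the zero section $\varepsilon:S\to A$ sends sections of the middle term to sections of $\Omega^1_S/\cN$.

\begin{Lem}\label{L:lift}
Let $e$ be a section of $\omega_1$ over an open set $U\subseteq S$. There is a unique section $\tilde e$ of $\Omega^1_A/\pi^*\cN$ over $\pi^{-1}(U)$ which maps to $e$ and satisfies $\varepsilon^*\tilde e=0$. The map $e\mapsto\tilde e$ is $\cO_S$-linear.
\end{Lem}

\begin{proof}
Applying $\pi_*$ to \eqref{E:cot} gives an exact sequence
\[
0\to\Omega^1_S/\cN\to\pi_*(\Omega^1_A/\pi^*\cN)\to\omega\xrightarrow{\ \partial\ }(\Omega^1_S/\cN)\otimes R^1\pi_*\cO_A .
\]
Up to sign, $\partial$ is the reduction modulo $\cN$ of the map $\omega\to\Omega^1_S\otimes H/\omega$ induced by $\nabla$ \cite[\S1.4.1]{Katz}. That map sends $\omega_1$ into $\cN\otimes\lambda_1$, by the definition of $\cN$. Hence $\partial(\omega_1)=0$, and $e$ lifts locally on $S$. The map $\varepsilon^*$ is an $\cO_S$-linear retraction of the first arrow, so exactly one local lift is killed by it. By uniqueness these lifts glue and depend linearly on $e$.
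\end{proof}

For $r\ge1$ define the line bundle
\[
\cP_r=\cN\otimes\omega_1^r\simeq\omega_1^{r+2}\delta^{-1}.
\]
Let $\mathrm{pr}_a:A^r\to A$ be the projections. For local generators $\nu$ of $\cN$ and $e$ of $\omega_1$, put
\begin{equation}\label{E:Phi}
\Phi(\nu\otimes e^r)=\nu\wedge\mathrm{pr}_1^*\tilde e\wedge\dots\wedge\mathrm{pr}_r^*\tilde e .
\end{equation}
Locally on $A^r$, each $\mathrm{pr}_a^*\tilde e$ is a $1$-form defined up to a multiple of $\nu$, and this ambiguity is killed by the first factor. The expression is linear in $\nu$ and homogeneous of degree $r$ in $e$. It therefore defines an $\cO_S$-linear map $\Phi$ from $\cP_r$ to the direct image of $\Omega^{r+1}_{A^r}$.

We need this after a base change. Call $\rho:T\to S$ a \emph{good cover} if $T$ is smooth and projective over $W$ with geometrically connected fibres, and $\rho$ is finite, surjective, and generically \'etale on the special fibre. The identity is a good cover. The scheme
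\[
Y=A^r\times_ST
\]
is then smooth and projective over $W$, with geometrically connected fibres. Pulling back \eqref{E:Phi} and extending $\cO_T$-linearly, we obtain maps
\[
\Phi:H^0(T_m,\rho^*\cP_r)\to H^0(Y_m,\Omega^{r+1}_{Y_m})\qquad(m\ge1),
\]
compatible with reduction modulo $p$.

\begin{Def}
A rational function $u$ on $T_1$ is \emph{transverse} if $du\wedge\rho^*\bar\nu\ne0$, where $\nu$ is any local generator of $\cN$.
\end{Def}

\begin{Prop}\label{P:criterion}
Let $g,g'\in H^0(T_1,\rho^*\cP_r)$ be nonzero sections whose ratio $u=g'/g$ is transverse. Then $\Phi(g)$ and $\Phi(g')$ are not both closed.
\end{Prop}

\begin{proof}
We have $\Phi(g')=u\,\Phi(g)$, so it is enough to show that $du\wedge\Phi(g)\ne0$. Work over the generic point of $T_1$ and write $g=\gamma\cdot\rho^*(\bar\nu\otimes\bar e^r)$ with $\gamma\neq0$. Since $T_1$ is a surface, the pullback of $\Omega^2_{T_1}$ tensored with $\Omega^r_{Y_1/T_1}$ is a subbundle of $\Omega^{r+2}_{Y_1}$. The form $du\wedge\Phi(g)$ lies in it and equals
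\[
\gamma\,(du\wedge\rho^*\bar\nu)\otimes(\mathrm{pr}_1^*\bar e\wedge\dots\wedge\mathrm{pr}_r^*\bar e).
\]
The first factor is nonzero by assumption. The second is a product of nonzero relative $1$-forms coming from distinct factors of $A^r$, so it is nonzero as well.
\end{proof}

Transverse functions are plentiful. A very ample line bundle on $S_1$ separates tangent vectors, in particular a nonzero tangent vector killed by $\bar\nu$. So the ratio of two general sections is transverse.

\begin{Thm}\label{T:kuga}
As $r\to\infty$, the rank of
\[
d:H^0\bigl((A^r)_1,\Omega^{r+1}\bigr)\to H^0\bigl((A^r)_1,\Omega^{r+2}\bigr)
\]
is at least
\[
\frac{(\cM\cdot\cM)}{4(p+1)^2}\,r^2-O(r),
\]
where $(\cM\cdot\cM)>0$ is the self-intersection number on $S_1$.
\end{Thm}

\begin{proof}
Fix $a_0$ with $\cM^{a_0}$ very ample. After enlarging $k$, fix sections $s_0,s_1$ of it over $S_1$ with transverse ratio. Write $r+2=a(p+1)+b$ with $0\le b\le p$. By \eqref{E:key},
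\[
\cP_r\simeq\cH^a\otimes\cM^{a_0}\otimes\cL_r,\qquad\text{where }\cL_r=\cM^{a-a_0}\omega_1^b\delta^{-1}.
\]
By Lemma \ref{L:hasse} and Proposition \ref{P:criterion}, the $k$-linear map
\[
g\mapsto\bigl(d\Phi(h^as_0g),\ d\Phi(h^as_1g)\bigr)
\]
is injective on $H^0(S_1,\cL_r)$. The rank of $d$ is therefore at least $\frac12h^0(S_1,\cL_r)$. There are finitely many values of $b$, so Serre vanishing and Riemann--Roch give $h^0(S_1,\cL_r)=\frac12(\cM\cdot\cM)a^2+O(a)$.
\end{proof}

\subsection{Passing to a cover}\label{SS:cover}

To reach degree $p$ we must take $a=1$ in the last proof, and then the ample factor need not have any sections. We create them on a cover.

\begin{Lem}\label{L:cover}
Let $\cL$ be an ample line bundle on $S$ and let $N\ge1$. After enlarging $k$, there are a good cover $\rho:T\to S$, a finite abelian group $\Gamma$ of order prime to $p$ acting on $T$ over $S$, and sections $f_0,\dots,f_N\in H^0(T,\rho^*\cL)$, such that:
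\begin{enumerate}
\item the $\bar f_a$ are nonzero eigenvectors for pairwise distinct characters $\Gamma\to k^\times$;
\item $\bar f_a/\bar f_b$ is transverse whenever $a\ne b$.
\end{enumerate}
\end{Lem}

\begin{proof}
Choose $\ell\ge2$ prime to $p$ such that $\cL^\ell$ is very ample and $H^1(S_1,\cL^\ell)=0$. Enlarge $k$ so that it contains the $\ell$-th roots of unity. By Bertini's theorem, after a further enlargement, there are sections $\bar s_0,\dots,\bar s_N$ of $\cL^\ell$ over $S_1$ whose zero divisors are smooth, have no common component and together have simple normal crossings, and whose ratios are all transverse. By the vanishing of $H^1$ they lift to sections $s_a\in H^0(S,\cL^\ell)$.

Let $T$ be the subscheme of the total space of $\cL^{\oplus(N+1)}$ defined by
\[
f_a^\ell=s_a\qquad(0\le a\le N),
\]
where the $f_a$ are the tautological sections. It is finite and flat over $S$, and $\Gamma=\mu_\ell^{N+1}$ acts on it by scaling the $f_a$. At any point of $S_1$, those $\bar s_a$ which vanish are part of a system of local coordinates. As $\ell$ is prime to $p$, it follows that $T_1$ is smooth, and hence that $T$ is smooth over $W$. Away from the divisors, $T_1\to S_1$ is a $\Gamma$-torsor. The inertia group along the $a$-th divisor is the $a$-th factor of $\Gamma$. These factors generate $\Gamma$, so $T_1$ is geometrically connected, and so is the generic fibre. Thus $\rho$ is a good cover, and (1) is clear. Finally,
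\[
\ell\,d\log(\bar f_a/\bar f_b)\wedge\rho^*\bar\nu=\rho^*\bigl(d\log(\bar s_a/\bar s_b)\wedge\bar\nu\bigr),
\]
which is nonzero because $\rho$ is generically \'etale on $T_1$. This gives (2).
\end{proof}

It is convenient to measure the failure of closedness by a number.

\begin{Def}
For $Y$ smooth and proper over $W$, let $e^i_m(Y)$ be the $k$-dimension of the image of
\[
H^0(Y_m,\Omega^i_{Y_m})\to H^0(Y_1,\Omega^{i+1}_{Y_1}),\qquad\eta\mapsto d\bar\eta .
\]
\end{Def}

By flat base change, $e^i_m(Y)$ does not change when $k$ is enlarged. Note that $e^i_1(Y)$ is the rank of $d$ on the global $i$-forms of the special fibre. Put
\[
i_m=p^m+p^{m-1}-1,\qquad\text{so that }i_1=p .
\]

\begin{Prop}\label{P:big}
For all $m,N\ge1$ there are a finite field $k$ and a smooth projective $W(k)$-scheme $Y$, with geometrically connected fibres, such that $e^{i_m}_m(Y)\ge N$.
\end{Prop}

\begin{proof}
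Let $q=p^{m-1}$ and $r=i_m-1=q(p+1)-2$. Then $r\ge1$, and by \eqref{E:key}
\[
\cP_r\simeq\cH^q\otimes\cL,\qquad\text{where }\cL=\cM^q\delta^{-1}.
\]
The bundle $\cL$ is ample by Proposition \ref{P:surface}. Take $T$ and $f_0,\dots,f_N$ as in Lemma \ref{L:cover}, and let $Y=A^r\times_ST$. With $h_m$ as in Lemma \ref{L:hasse}, define
\[
\eta_a=\Phi(\rho^*h_m\cdot f_a)\in H^0(Y_m,\Omega^{i_m}_{Y_m})\qquad(0\le a\le N).
\]
The reductions $\rho^*h^q\cdot\bar f_a$ are nonzero and have transverse ratios. By Proposition \ref{P:criterion}, at most one of the forms $d\bar\eta_a$ is zero. The group $\Gamma$ acts on $Y$ over $A^r$, and both $\Phi$ and $d$ are equivariant. The nonzero $d\bar\eta_a$ are therefore eigenvectors for distinct characters, so they are linearly independent.
\end{proof}

\begin{Rem}
One degree lower, the same attempt would use $\omega_1^p=\cH\otimes\omega_2$. The bundle $\omega_2$ is not ample, so Lemma \ref{L:cover} does not apply. This is how the construction respects the bound of Deligne and Illusie.
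\end{Rem}

\subsection{Proof of Theorem \ref{T:intro1} and Theorem \ref{T:intro3}}\label{SS:proof}

It remains to adjust the dimension, the degree and the base ring. For the first we use a standard weak Lefschetz argument.

\begin{Lem}\label{L:cut}
Let $Y$ be a smooth projective $\Z_p$-scheme of relative dimension $n\ge2$, with geometrically connected fibres. There is a smooth projective subscheme $X\subset Y$ of relative dimension $n-1$, with geometrically connected fibres, such that $e^i_m(X)\ge e^i_m(Y)$ for all $m$ and all $i<n-1$.
\end{Lem}

\begin{proof}
Fix a projective embedding of $Y$. By Serre duality and Serre vanishing, for all large $a$ we have
\begin{equation}\label{E:ESZ}
H^t\bigl(Y_1,\Omega^s_{Y_1}(-ca)\bigr)=0\qquad\text{for all }s\ge0,\ t<n,\ c\ge1 .
\end{equation}
By Bertini's theorem over finite fields \cite[Theorem 1.1]{Poo}, for all large $a$ some hypersurface of degree $a$ over $\F_p$ meets $Y_1$ in a smooth divisor. Lift its equation to $\Z_p$ and let $X$ be the resulting divisor in $Y$. It is smooth over $\Z_p$, and its fibres are geometrically connected because they are ample and $n\geq2$.

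Restriction commutes with $d$ and with reduction modulo $p$. It is therefore enough to prove that
\[
H^0(Y_1,\Omega^j_{Y_1})\to H^0(X_1,\Omega^j_{X_1})
\]
is injective for $1\le j\le n-1$. From \eqref{E:ESZ} we get $H^t(X_1,\Omega^s_{Y_1}|_{X_1}(-ca))=0$ for $t<n-1$ and $c\ge1$. Using the exact sequences
\[
0\to\Omega^{s-1}_{X_1}(-a)\to\Omega^s_{Y_1}|_{X_1}\to\Omega^s_{X_1}\to0
\]
and induction on $s$, we deduce that $H^t(X_1,\Omega^s_{X_1}(-ca))=0$ for $s+t<n-1$ and $c\ge1$. Now the map in question is the composite
\[
H^0(Y_1,\Omega^j_{Y_1})\to H^0(X_1,\Omega^j_{Y_1}|_{X_1})\to H^0(X_1,\Omega^j_{X_1}).
\]
The kernels of the two arrows are $H^0(Y_1,\Omega^j_{Y_1}(-a))$ and $H^0(X_1,\Omega^{j-1}_{X_1}(-a))$, and both vanish.
\end{proof}

\begin{Thm}\label{T:main}
Let $m,N\ge1$ and $n>i_m$. There is a smooth projective $\Z_p$-scheme $X$ of relative dimension $n$, with geometrically connected fibres, such that
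\[
e^i_m(X)\ge N\qquad\text{for all } i \text{ with } i_m\le i<n .
\]
\end{Thm}

\begin{proof}
Take $Y$ over $W(k)$ as in Proposition \ref{P:big}. Its Weil restriction $Y'$ along the finite \'etale extension $\Z_p\to W(k)$ is smooth and projective over $\Z_p$. Over $W(k)$ it becomes the product of the Galois conjugates of $Y$. So it has geometrically connected fibres, and pulling back forms along the projection to $Y$ shows that $e^{i_m}_m(Y')\ge N$.

Let $E$ be an elliptic curve over $\Z_p$, and let $w_1,\dots,w_n$ be the invariant $1$-forms on $E^n$ coming from a generator on each factor. Put $Y''=Y'\times E^n$. For a form $\eta$ on $Y'_m$ and $0\le b\le n$ we have
\[
d(\eta\wedge w_1\wedge\dots\wedge w_b)=d\eta\wedge w_1\wedge\dots\wedge w_b ,
\]
and wedging with $w_1\wedge\dots\wedge w_b$ is injective on forms coming from $Y'_1$. Thus $e^i_m(Y'')\ge N$ for $i_m\le i<n$. The relative dimension of $Y''$ exceeds $n$. Apply Lemma \ref{L:cut} repeatedly until it equals $n$.
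\end{proof}

\begin{Cor}\label{C:sharp}
Theorem \ref{T:intro1} holds.
\end{Cor}

\begin{proof}
If $i<p$, all global $i$-forms on the special fibre are closed by \cite[Corollaire 2.4]{DI}. If $p\le i<n$, apply Theorem \ref{T:main} with $m=1$.
\end{proof}

\subsection{Consequences for the Hodge--de Rham spectral sequence}\label{SS:consequences}

From now on $k=\overline{\F}_p$ and $W=W(k)$. Global forms pull back along rational maps between smooth proper varieties. For this reason the pathology cannot be removed by blowing up, or by passing to a separable cover.

\begin{Cor}\label{C:birational}
There is a smooth projective $W$-scheme $X$ of relative dimension $p+1$ with the following property. If $Z$ is a smooth proper $k$-variety admitting a dominant separable rational map to $X_1$, then the Hodge--de Rham spectral sequence of $Z$ does not degenerate at $E_1$. In particular $\Fr_*\Omega^\bullet_Z$ is not isomorphic to the direct sum of its shifted cohomology sheaves.
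\end{Cor}

\begin{proof}
Take $X$ with a non-closed $p$-form $\eta$ on $X_1$. The rational map is defined outside a subset of codimension at least $2$, so the pullback of $\eta$ extends to $Z$. By separability the pullback of $d\eta$ is nonzero. For the last assertion, such a decomposition and the Cartier isomorphism would give $\dim H^s_{\mathrm{dR}}(Z)=\sum_{i+j=s}h^j(Z,\Omega^i_Z)$ for all $s$, which forces degeneration.
\end{proof}

We also obtain nonzero differentials in other bidegrees.

\begin{Cor}\label{C:bidegrees}
Let $i,j\ge0$, and suppose that $i\ge p$ or $j\ge p+1$. There is a smooth projective $W$-scheme $X$ for which $d_1:H^j(X_1,\Omega^i)\to H^j(X_1,\Omega^{i+1})$ is nonzero.
\end{Cor}

\begin{proof}
Let $n=p+1$, and take $X$ and $\eta$ as in the previous proof. This settles $(i,j)=(p,0)$. By Serre duality there is $x\in H^n(X_1,\cO)$ with $x\cup d\eta\ne0$. The map $d_1:H^n(X_1,\Omega^{n-1})\to H^n(X_1,\Omega^n)$ is zero, because $H^{2n}_{\mathrm{dR}}(X_1)\neq0$. Applying the Leibniz rule to $x\cup\eta$ gives $d_1x\ne0$, which settles $(i,j)=(0,p+1)$. The remaining cases follow from the K\"unneth formula, on multiplying $X$ by a large power of an elliptic curve.
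\end{proof}

Our method does not decide the bidegrees with $i<p$, $j\le p$ and $i+j\ge p$.

Finally, for $X$ smooth and proper over $W$, the differentials in the Hodge--de Rham spectral sequence of $X/W$ are torsion, since the sequence degenerates in characteristic zero. Theorem \ref{T:main} shows that their order is not bounded in terms of $p$.

\begin{Cor}\label{C:integral}
For every $m\ge1$ there is a smooth projective $W$-scheme $X'$ such that
\[
d_1:H^2(X',\Omega^{i_m}_{X'})\to H^2(X',\Omega^{i_m+1}_{X'})
\]
is not killed by $p^{m-1}$.
\end{Cor}

\begin{proof}
Write $i=i_m$. Take $X$ over $W$ and $\eta\in H^0(X_m,\Omega^i)$ with $d\bar\eta\neq0$. As $\Omega^{i+1}_{X_m}$ is flat over $W/p^m$, we have $p^{m-1}d\eta\ne0$.

By the Godeaux--Serre construction, carried out over $W$ (see \cite[\S20]{Ser} and \cite[\S4.2]{Ray}), there is a smooth complete intersection $Z'$ of relative dimension $3$ on which $G=\Z/p^m$ acts freely. Let $Z=Z'/G$. Since $H^1(Z',\cO)=H^2(Z',\cO)=0$, the Hochschild--Serre spectral sequence gives
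\[
H^2(Z,\cO_Z)=H^2(G,W)\simeq W/p^m .
\]
The ring $W$ is a principal ideal domain, so $W/p^m[-2]$ is a direct summand of $R\Gamma(Z,\cO_Z)$.

Put $X'=X\times_WZ$. For each $s$, the K\"unneth formula
\[
R\Gamma(X',\Omega^s_X\boxtimes\cO_Z)\simeq R\Gamma(X,\Omega^s_X)\otimes^L_WR\Gamma(Z,\cO_Z)
\]
exhibits $H^0(X_m,\Omega^s_{X_m})$ as a direct summand of $H^2(X',\Omega^s_X\boxtimes\cO_Z)$, and hence of $H^2(X',\Omega^s_{X'})$. The component of the de Rham differential of $X'$ from $\Omega^i_X\boxtimes\cO_Z$ to $\Omega^{i+1}_X\boxtimes\cO_Z$ is $d_X\otimes1$. So the component of $d_1$ between our two summands is
\[
d:H^0(X_m,\Omega^i_{X_m})\to H^0(X_m,\Omega^{i+1}_{X_m}),
\]
which is not killed by $p^{m-1}$.
\end{proof}

\end{document}
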